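\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{classical}{Theorem}
\renewcommand{\theclassical}{\Alph{classical}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}

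\title[Cordes' Theorem and Singular Solutions]{Cordes' Theorem and Singular Solutions with Ellipticity Ratio $1+n^{-c}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Cordes, viscosity solutions of $F(D^2u)=0$ in dimension $n$ are $C^{2,\alpha}$ if the ellipticity ratio of $F$ is at most $1+c_0n^{-1/2}$. Chu recently constructed $C^{1,1}\setminus C^2$ solutions, in a sequence of dimensions, with ellipticity ratio of order $n^{3/2}$. In every sufficiently large dimension, we construct such a solution for a smooth operator with ellipticity ratio $1+n^{-c}$, where $c>0$ is an absolute constant. Hence the largest ratio that forces $C^2$ regularity exceeds $1$ by an amount lying between two negative powers of $n$. Our solution is real analytic away from the origin and is self-similar under a discrete group of dilations. With the same ellipticity ratio, we also obtain solutions whose Hessians blow up like a power of the distance to the origin.
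\end{abstract}

\maketitle

\section{Introduction}

Let $\Sym(n)$ be the space of real symmetric $n\times n$ matrices. An operator $F:\Sym(n)\to\R$ is \emph{uniformly elliptic} with constants $\Lambda\geq\lambda>0$ if
\begin{equation}\label{eq:ellipticity}
\lambda\tr N\leq F(M+N)-F(M)\leq\Lambda\tr N
\quad\text{whenever }M,N\in\Sym(n)\text{ and }N\geq0.
\end{equation}
We call $\Lambda/\lambda$ the \emph{ellipticity ratio}.

In the plane, viscosity solutions of $F(D^2u)=0$ are classical for every ratio, by the work of Nirenberg \cite{Nirenberg}. In higher dimensions, Cordes proved an interior $C^{1,\alpha}$ estimate for linear nondivergence equations whose coefficient matrices have nearly equal eigenvalues; see \cite[Satz~8]{Cordes} and \cite[Appendix~2]{BW}. Applied to first derivatives, together with the usual approximation by smooth solutions, it gives the following result.

\begin{classical}[Cordes \cite{Cordes}]\label{thm:cordes}
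There is an absolute constant $c_0>0$ such that, if $F$ satisfies \eqref{eq:ellipticity} with $\Lambda/\lambda\leq1+c_0n^{-1/2}$, then every continuous viscosity solution of $F(D^2u)=0$ in $B_1\subset\R^n$ belongs to $C^{2,\alpha}_{\mathrm{loc}}(B_1)$ for some $\alpha>0$.
\end{classical}

Some restriction on $F$ is necessary. Nonclassical solutions were found by Nadirashvili--Vl\u{a}du\c{t} \cite{NV07} in dimension twelve, by Nadirashvili--Tkachev--Vl\u{a}du\c{t} \cite{NTV} in dimension five, and recently by Kim \cite{Kim} in dimension four. For examples with unbounded Hessian, see \cite{NV13,Kim}. The starting point of this paper is a theorem of Chu \cite[Theorem~1.1]{Chu}. It states that $\tr(X^3)/\sqrt{\tr(X^2)}$, on the space of traceless symmetric $m\times m$ matrices with $m\geq3$, is a $C^{1,1}\setminus C^2$ solution of an equation with
$$
\lambda=1,\qquad \Lambda=1+(m+3)(n+3),\qquad n=m(m+1)/2-1.
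$$
Chu \cite{Chu-Jordan} then extended this to all simple Euclidean Jordan algebras of rank at least three, with an analogous bound. Adding dummy variables to a fixed example gives a ratio independent of $n$; for instance, the five-dimensional examples in \cite{Chu-singular} have ratio $1+44\sqrt5$. We ask how close to the range of Theorem \ref{thm:cordes} singular solutions can come.

\subsection{Singular solutions with ratio $1+n^{-c}$}
Throughout the paper, $c$ and $C$ denote positive absolute constants. Our main result is the following.

\begin{theorem}\label{thm:main}
There exists $c>0$ with the following property. For every sufficiently large $n$, there exist $F\in C^\infty(\Sym(n))$ with $F(0)=0$, satisfying \eqref{eq:ellipticity} with
$$
\lambda=1\quad\text{and}\quad\Lambda=1+n^{-c},
$$
and a viscosity solution $w$ of $F(D^2w)=0$ in $\R^n$ that is not twice differentiable at $0$. The function $w$ lies in $C^{1,1}(\R^n)$, is real analytic in $\R^n\setminus\{0\}$, and satisfies $w(\varrho x)=\varrho^2w(x)$ for some $\varrho>1$.
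\end{theorem}

Compared with \cite[Theorem~1.1]{Chu}, the ratio drops from order $n^{3/2}$ to $1+n^{-c}$, every large dimension is covered, and the operator is smooth. In exchange, $w$ is homogeneous only under a discrete group of dilations. Stronger singularities occur with the same ellipticity constants.

\begin{theorem}\label{thm:unbounded}
The function $w$ in Theorem \ref{thm:main} can be chosen so that the following holds for every $0<\alpha\leq n^{-C}$. The function $w_\alpha:=|x|^{-\alpha}w$ is a viscosity solution of $F_\alpha(D^2w_\alpha)=0$ in $\R^n$, where $F_\alpha$ is positively homogeneous of degree one and satisfies \eqref{eq:ellipticity} with $\lambda=1$ and $\Lambda=1+n^{-c}$. Moreover, $w_\alpha\notin C^{1,\beta}(B_1)$ for every $\beta>1-\alpha$.
\end{theorem}

\begin{remark}\label{rem:cubic}
Quotients of harmonic cubics, such as those in \cite{NTV,Chu,Chu-Jordan}, cannot give Theorem \ref{thm:main}. If $P\neq0$ is a harmonic cubic form and $P/|x|$ solves a uniformly elliptic equation, then $\Lambda/\lambda\geq7/4$.
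\end{remark}

\subsection{The regularity threshold}
Let $\kappa_n$ be the supremum of all $\kappa\geq1$ such that every continuous viscosity solution of every equation $F(D^2u)=0$ in $B_1\subset\R^n$ with $\Lambda/\lambda\leq\kappa$ is $C^2$.

\begin{corollary}\label{cor:threshold}
There exist $c,C>0$ such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all sufficiently large $n$, we have $c_0n^{-1/2}\leq\kappa_n-1\leq n^{-c}$.
\item For every $\varepsilon\in(0,1/2)$ and every $n\geq\varepsilon^{-C}$, some equation in $\R^n$ with ellipticity ratio $1+\varepsilon$ has a viscosity solution that is not in $C^{1,1-\varepsilon^C}(B_1)$.
\end{enumerate}
\end{corollary}

Thus $\kappa_n-1$ decays polynomially, and the least dimension in which a singular solution with ratio $1+\varepsilon$ exists lies between two powers of $1/\varepsilon$. We do not determine the exact power. Our $c$ is small, and we do not know whether $\kappa_n-1=n^{-1/2+o(1)}$.

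We now outline the construction. As in \cite{NV07,NTV,Chu}, we first find the function and then build the operator from its Hessians. It suffices that every difference $M$ of two Hessians has trace much smaller than its trace norm. We take $w$ close to $|x|^2g(\xi,\tau)$, up to a quadratic form. Here $\xi_i=\ip{A_ix}{x}/|x|^2$ for suitable random involutions $A_i$, and $\tau$ is a small multiple of $-\log|x|$. The condition on $M$ then becomes a viscous Hamilton--Jacobi equation for $g$, in which a small forcing is allowed in proportion to the trace norm of $D^2g$. We need a nontrivial solution that is periodic in $\tau$.

Our solution has $T$ blocks of variables, whose amplitudes decay one after another. Each decay supplies an amount of forcing independent of $T$, while restoring all the blocks together costs only $\sqrt T$. With a convex Hamiltonian, the amounts supplied would telescope and have a bounded sum. We avoid this with a convex--concave Hamiltonian, obtained as the value of a cyclic zero-sum game.

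Several devices come from earlier work. The formula for $F_\alpha$ and the treatment of the origin follow Chu \cite{Chu}. A quadratic form rotating slowly with $\log|x|$, and a large quadratic term that allows the degree to be lowered, both appear in Kim \cite[Section~5 and Remark~4.3]{Kim}. Estimate \eqref{eq:haagerup} is a matrix analogue of Haagerup's inequality \cite{Haagerup} for words of length two.

Section \ref{sec:involutions} constructs the involutions, and Section \ref{sec:profile} constructs $g$. Theorems \ref{thm:main} and \ref{thm:unbounded} are proved in Section \ref{sec:main}. Section \ref{sec:rest} proves Corollary \ref{cor:threshold} and Remark \ref{rem:cubic}.

\section{Preliminary: Almost orthogonal involutions}\label{sec:involutions}

We write $\norm M$, $\norm M_F$, and $\norm M_1$ for the operator norm, the Frobenius norm, and the trace norm (the sum of the singular values).

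\begin{lemma}\label{lem:involutions}
If $n\geq Ck^4$, then there exist $A_1,\dots,A_k\in\Sym(n)$ with $A_i^2=I$ and $|\tr A_i|\leq1$ such that, with $A_0:=I$,
\begin{gather}
\textstyle\sum_{0\leq i\neq j\leq k}\ip{A_iv}{A_j\tilde v}^2\leq C|v|^2|\tilde v|^2\quad\text{for all }v,\tilde v\in\R^n,\label{eq:haagerup}\\
\textstyle\sum_{0\leq i\neq j\leq k}|\tr(A_iA_j)|\leq n/2.\label{eq:traces}
\end{gather}
\end{lemma}

\begin{proof}
Let $J$ be diagonal with entries $\pm1$ and $|\tr J|\leq1$. Let $A_i:=O_iJO_i^T$, where the $O_i$ are independent and Haar distributed in $O(n)$, and let $\bar A_i:=A_i-n^{-1}(\tr J)I$. A $2$-Lipschitz function on $\mathbb S^{n-1}$ deviates from its mean by more than $s$ with probability at most $2e^{-cns^2}$; see \cite[Theorem~5.1.4]{Vershynin}. Applying this to $\omega\mapsto\ip{J\omega}{\omega}$ and polarizing, we get
\begin{equation}\label{eq:subgaussian}
\E\exp\ip{\bar A_iv}{\tilde v}\leq\exp\bigl(C_1|v|^2|\tilde v|^2/n\bigr)\quad\text{for all }v,\tilde v\in\R^n.
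\end{equation}
Recall also that the unit sphere of $\R^d$ has a $1/6$-net with at most $13^d$ points, and that the norm of a trilinear form is at most twice its maximum over a product of such nets.

For fixed unit vectors $h,v,\tilde v$, \eqref{eq:subgaussian} shows that $\sum_{i\geq1}h_i\ip{\bar A_iv}{\tilde v}>s$ with probability at most $e^{-n(s-C_1)}$. A union bound over nets gives an event $\Omega$, of probability at least $7/8$, on which $\norm{\sum_{i=0}^kh_iA_i}\leq C_2|h|$ for all $h\in\R^{k+1}$.

Next fix unit vectors $(h_{ij})_{0\leq i<j\leq k}$, $v$, and $\tilde v$, and let $v_j:=\sum_{i<j}h_{ij}A_iv$. This vector depends only on the $A_i$ with $i<j$. Successive conditioning and \eqref{eq:subgaussian} give
$$\textstyle
\E\exp\bigl(n\sum_j\ip{\bar A_j\tilde v}{v_j}-C_1n\sum_j|v_j|^2\bigr)\leq1.
$$
On $\Omega$ we have $\sum_j|v_j|^2\leq C_2^2$. Hence the probability that $\Omega$ occurs and $\sum_j\ip{\bar A_j\tilde v}{v_j}>s$ is at most $e^{-n(s-C_1C_2^2)}$. Replacing $\bar A_j$ by $A_j$ changes this sum by at most $C_2\sqrt k/n$. A second union bound, over at most $13^{3n}$ points, bounds the part $i<j$ of \eqref{eq:haagerup} with probability at least $3/4$. The part $i>j$ follows by exchanging $v$ and $\tilde v$.

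Finally, $\tr(A_iA_j)=\sum_l\ip{A_je_l}{A_ie_l}$, so \eqref{eq:subgaussian} gives $\E|\tr(A_iA_j)|\leq C\sqrt n$ for $i<j$. By Markov's inequality, \eqref{eq:traces} holds with probability at least $3/4$.
\end{proof}

Fix such matrices. For $h\in\R^{k+1}$ and $v\in\R^n$, let $A_h:=\sum_{i=0}^kh_iA_i$, and define the linear map $E_v:\R^{k+1}\to\R^n$ by $E_vh:=A_hv$. Then \eqref{eq:haagerup} reads
\begin{equation}\label{eq:gram}
\norm{E_v^TE_{\tilde v}-\ip{v}{\tilde v}I}_F\leq C|v||\tilde v|.
\end{equation}
In particular, $\norm{E_v}\leq C|v|$ and $\norm{A_h}\leq C|h|$. By \eqref{eq:traces}, $\norm{A_h}_F^2\geq n|h|^2/2$. Therefore
\begin{equation}\label{eq:bulk}
cn|h|\leq\norm{A_h}_1\leq Cn|h|.
\end{equation}
For unit vectors $\omega,\tilde\omega$, let $d(\omega,\tilde\omega):=\min\{|\omega-\tilde\omega|,|\omega+\tilde\omega|\}$.

\begin{lemma}\label{lem:reading}
Let $h,\tilde h\in\R^{k+1}$, $Y,\tilde Y\in\Sym(k+1)$, and $\omega,\tilde\omega\in\mathbb S^{n-1}$. Set
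$$
M:=\bigl(A_h+E_\omega YE_\omega^T\bigr)-\bigl(A_{\tilde h}+E_{\tilde\omega}\tilde YE_{\tilde\omega}^T\bigr).
$$
Then
$$
n|h-\tilde h|\leq C\norm M_1\quad\text{and}\quad
\bigl(\norm Y_1-C\norm Y\bigr)\,d(\omega,\tilde\omega)\leq C\norm M_1.
$$
\end{lemma}

\begin{proof}
The matrix $S:=M-A_{h-\tilde h}$ has rank at most $2k+2$. Composing $M$ with the orthogonal projection onto $\ker S$ and using \eqref{eq:bulk}, we get $\norm M_1\geq(cn-Ck)|h-\tilde h|$. This proves the first inequality, and also $\norm S_1\leq C\norm M_1$.

Write $\omega=\cos\vartheta\,\tilde\omega+\sin\vartheta\,v$, where $0\leq\vartheta\leq\pi$ and $v\perp\tilde\omega$ is a unit vector. Then $d(\omega,\tilde\omega)\leq\sqrt2\sin\vartheta$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the range of $E_{\tilde\omega}$. We have
$$
\Pi S=\sin\vartheta\,(\Pi E_v)YE_\omega^T.
$$
By \eqref{eq:gram}, the Gram matrix of the map $(h_1,h_2)\mapsto E_vh_1+E_{\tilde\omega}h_2$ is within $C$ of the identity in the Frobenius norm. So at most $C$ of its singular values are less than $1/2$. The same is true of $E_\omega$. It is also true of $\Pi E_v$, because $\Pi E_vh_1=E_vh_1+E_{\tilde\omega}h_2$ for some $h_2$ depending linearly on $h_1$. Hence there are matrices $B_1,B_2$ of norm at most $2$ such that $B_1\Pi E_v$ and $B_2E_\omega$ are orthogonal projections of corank at most $C$. It follows that
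$$
4\norm S_1\geq\norm{B_1\Pi SB_2^T}_1\geq\sin\vartheta\,\bigl(\norm Y_1-C\norm Y\bigr).\qedhere
$$
\end{proof}

\section{Construction of a periodic profile}\label{sec:profile}

Let $\delta>0$ be smaller than an absolute constant, and let $n\geq\delta^{-C_0}$, where $C_0$ is a large absolute constant. Set
\begin{equation}\label{eq:parameters}
T:=2\lceil\delta^{-14}\rceil,\quad r:=\delta^{22},\quad L:=\lfloor n^{1/5}\rfloor,\quad k:=(T+1)L+3,\quad \nu:=\frac{2L}{\delta^3n}.
\end{equation}
The letter $K$ denotes any quantity bounded by $\delta^{-C}$ with $C$ independent of $C_0$. In particular, this bound does not involve $L$ or $\nu$. Only finitely many such quantities occur. By choosing $C_0$ last, we may therefore use
\begin{equation}\label{eq:hierarchy}
K\leq\sqrt L,\qquad K\nu^{1/4}\leq1,\qquad Kk^4\leq n.
\end{equation}

By \eqref{eq:haagerup}, there is a closed ball $\mathcal B\subset\R^k$, centered at $0$ and of absolute radius $R_*\geq1$, whose interior contains $(\ip{A_i\omega}{\omega})_{i=1}^k$ for every unit vector $\omega$. For two points $X=(\xi,\tau)$ and $\tilde X=(\tilde\xi,\tilde\tau)$ of $\mathcal B\times\R/T\Z$ and a function $v$, we write
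$$
[v]:=|v(X)-v(\tilde X)|.
$$
Here $[\tau]$ is the distance in $\R/T\Z$. The symbols $Dg$ and $D^2g$ refer to $\xi$ only, and a dot denotes $d/d\tau$. Norms of higher derivatives are norms of multilinear forms.

\begin{proposition}\label{prop:profile}
There exist $g\in C^3(\mathcal B\times\R/T\Z)$, independent of $\xi_k$, and a function $W$ on the same set, with values in the diagonal $k\times k$ matrices, such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The derivatives of $g$ in $(\xi,\tau)$ of order at most two are bounded by $K$, and those of order three by $K\sqrt L$. In the operator norm, $W$ is bounded by $K$ and is $K\sqrt L$-Lipschitz. The rank of $D^2g-W$ is at most $T+2$.
\item $\norm W_1\geq c\delta^3L$ and $[\tau]\leq C\delta^{-7}[Dg]$.
\item The function $f:=\nu^{-1}(g-\xi\cdot Dg)-g_\tau+\delta^3L^{-1}\tr W$ satisfies, for all $X$ and $\tilde X$,
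$$
[f]\leq C\delta\bigl(\nu^{-1}[Dg]+\delta^3L^{-1}\norm{W(X)}_1[\xi]\bigr).
$$
\end{enumerate}
\end{proposition}

\subsection{Auxiliary lemmas}

The first lemma gives a convex--concave function that oscillates $T$ times along a closed curve, although the coordinates of the curve increase only at rate $1/T$.

\begin{lemma}\label{lem:game}
There exist smooth maps $\Psi_0:\R^T\to\R$ and $b:\R/T\Z\to[1,3]^T$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Psi_0$ is jointly convex and nondecreasing in the variables with even index, and jointly concave and nonincreasing in those with odd index. Moreover, $\sum_j|\partial_j\Psi_0|\leq2$, and each partial derivative of order at most five is bounded by $C$ on $[0,4]^T$.
\item $\dot b_j=1/T-\chi_j$, where $\chi_j\geq0$ and $\norm{\chi_j}_{C^5}\leq C$.
\item The function $\beta:=\Psi_0\circ b$ satisfies $|\beta|+|\dot\beta|+|\ddot\beta|\leq C$, and $\int_i^{i+1}\dot\beta^2\geq1/4$ for every integer $i$.
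\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{\cdot\}$ denote the fractional part, and define
$$
\Psi_*(z):=\max_{\mathsf p}\min_{\mathsf q}\sum_{i\text{ even}}\ \sum_{l\text{ odd}}\mathsf p_i\mathsf q_l\Bigl(z_i-z_l-\Bigl\{\frac{l-i}T\Bigr\}\Bigr),
$$
where $\mathsf p$ and $\mathsf q$ are probability vectors on the even and the odd indices in $\{1,\dots,T\}$. As a function of the even variables, $\Psi_*$ is a maximum of nondecreasing affine functions. By the minimax theorem, as a function of the odd variables it is a minimum of nonincreasing affine functions. It is $2$-Lipschitz for the $\ell^\infty$ norm. Let $\Psi_0$ be its convolution with the $T$-fold product of a fixed mollifier supported in $[-1/8,1/8]$. Then (a) holds, and $|\Psi_0-\Psi_*|\leq1/4$.

Fix a smooth $\chi\geq0$ supported in $(0,1)$ with integral one, and extend it $T$-periodically. Let $\chi_j(\tau):=\chi(\tau-j)$, and define $b_j$ by (b) and $b_j(j)=2$. Then $1\leq b_j\leq3$, and $b_j(i)=2-\{(j-i)/T\}$ for integers $i$. At an even time $i$, the pure strategy $i$ has payoff $0$ against every $l$, so $\Psi_*(b(i))\geq0$. At an odd time $l$, the pure strategy $l$ gives the payoff
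$$
-\{(i-l)/T\}-\{(l-i)/T\}=-1
$$
against every $i$, so $\Psi_*(b(l))\leq-1$. Thus $|\beta(i+1)-\beta(i)|\geq1/2$ for all integers $i$, and the integral bound follows from the Cauchy--Schwarz inequality. The upper bounds in (c) follow from (a) and $\sum_j(|\dot b_j|+|\ddot b_j|)\leq C$.
\end{proof}

Let $\phi\in C^5(\R)$ be the even function such that $\phi(t)=|t|$ for $|t|\geq1$ and $\phi''$ is a constant multiple of $(1-t^2)_+^4$. For $a\in\{r,\delta\}$, let $\phi_a(t):=a\phi(t/a)$ and $\hat\phi_a:=\phi_a-t\phi_a'$. Since $\phi''$ is nonincreasing on $[0,\infty)$, we have
\begin{equation}\label{eq:phi}
1-|\phi_a'|\leq a\phi_a'',\quad \frac{\phi_a'(t)}t\geq\frac1{\max\{|t|,a\}},\quad 0\leq\hat\phi_a\leq a,\quad|\hat\phi_a'|\leq a\phi_a''.
\end{equation}
We also have $\phi_a\geq ca$, and
\begin{equation}\label{eq:edge}
(a-|t|)_+\leq K(\phi_a'')^{1/4}\leq K\nu^{1/4}(1+\nu^{-1}\phi_a'').
\end{equation}
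Let $\psi$ be the even function with $\psi''=\phi_r'(t)/t$ and $\psi(0)=-\phi_r(0)$. Then $\psi$ is convex, $|\psi''|+|\psi'''|\leq K$, and $\psi-t\psi'=-\phi_r$. Set
$$
a_j:=\sqrt{b_j},\qquad\ell_j:=\frac{\chi_j}{2a_j}\geq0,\qquad\varphi_j(t,\tau):=a_j\phi_r(t)+\nu\ell_j\psi(t).
$$
Primes on $\varphi_j$ refer to $t$. Note that
\begin{equation}\label{eq:leak}
\varphi_j''\geq a_j\phi_r''\geq\phi_r'',\qquad\varphi_j-t\varphi_j'=a_j\hat\phi_r-\nu\ell_j\phi_r,\qquad\dot a_j+\ell_j=\frac1{2Ta_j}.
\end{equation}

Write points of $\R^{TL}=(\R^L)^T$ as $y=(y_1,\dots,y_T)$, with coordinates $y_{ji}$, and put $t_{ji}:=\sqrt L\,y_{ji}$. Define
$$
\Phi(y,\tau):=\frac1L\sum_{j,i}(-1)^j\varphi_j(t_{ji},\tau)
\quad\text{and}\quad
\Psi(V):=\delta^2\Psi_0\bigl(|V_1|^2,\dots,|V_T|^2\bigr).
$$
Both functions are convex in the even blocks and concave in the odd blocks. From now on,
$$
V:=D_y\Phi(y,\tau),\quad\text{that is,}\quad V_{ji}=(-1)^jL^{-1/2}\varphi_j'(t_{ji},\tau).
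$$
Since $|\psi'(t)|\leq K|t|$, we have
\begin{equation}\label{eq:V-bound}
|V_j|\leq\sqrt3+K\nu|y|\quad\text{and}\quad|D\Psi(V)|\leq4\delta^2\max_j|V_j|.
\end{equation}

The next lemma solves $G_\kappa+\Psi(D_sG)=0$, with initial datum $\Phi$, by characteristics.

\begin{lemma}\label{lem:HJ}
For $\kappa\in[1/2,2]$, the map $y\mapsto s:=y+\kappa D\Psi(V)$ is a diffeomorphism of $\R^{TL}$. The function
$$
G(s,\kappa,\tau):=\Phi(y,\tau)+\kappa\bigl(V\cdot D\Psi(V)-\Psi(V)\bigr)
$$
satisfies
\begin{equation}\label{eq:G}
D_sG=V,\quad G_\kappa=-\Psi(V),\quad G_\tau=\Phi_\tau(y,\tau),\quad G-s\cdot V=\Phi-y\cdot V-\kappa\Psi(V).
\end{equation}
For $|s|\leq R_*$, we have $|y|\leq C$ and $|V_j|\leq2$. On this set, $y$ is $K$-Lipschitz in $(s,\kappa,\tau)$, the derivatives of $G$ of order at most two are bounded by $K$, and those of order three by $K\sqrt L$. Finally, $D_s^2G-Z$ has rank at most $T$, where $Z$ is the diagonal matrix with entries
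\begin{equation}\label{eq:Z}
Z_{ji}:=\frac{(-1)^j\varphi_j''(t_{ji},\tau)}{1+2\kappa\delta^2|\partial_j\Psi_0|\,\varphi_j''(t_{ji},\tau)}.
\end{equation}
Here $\partial_j\Psi_0$ is evaluated at $(|V_1|^2,\dots,|V_T|^2)$.
\end{lemma}

\begin{proof}
The Jacobian matrix of the map is $I+\kappa BS$, where $B:=D^2\Psi(V)$ and $S:=D_y^2\Phi$. Let $J$ act by $(-1)^j$ on the $j$th block. Then $S$ is diagonal, $\norm S\leq K$, $JS\geq0$, and $Jv\cdot Bv\geq0$ for every $v$. Suppose $v+\kappa BSv=e$. Pairing with $JSv$ gives $v\cdot JSv\leq|e||Sv|$. Since $|Sv|^2\leq\norm S\,v\cdot JSv$, we get $|Sv|\leq\norm S|e|$. Hence
$$
\norm{(I+\kappa BS)^{-1}}\leq1+2\norm B\norm S.
$$
By \eqref{eq:V-bound}, $|y|\leq2|s|+1$. So the map is a proper local diffeomorphism, and therefore a diffeomorphism. The identities \eqref{eq:G} follow by differentiating the definitions of $G$ and $s$.

For $|y|\leq C$, the derivatives of $\Phi$ in $(y,\tau)$ of order at most two are bounded by $K$, and those of order three by $K\sqrt L$. The derivatives of $\Psi$ up to order three are bounded by $K$ when all $|V_j|\leq2$. By implicit differentiation, the first derivatives of $y$ are bounded by $K$ and the second by $K\sqrt L$. The bounds on $G$ now follow from \eqref{eq:G}.

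Let $B_0$ act by $2\delta^2\partial_j\Psi_0$ on the $j$th block. Then $B-B_0$ has rank at most $T$. We have $D_s^2G=S(I+\kappa BS)^{-1}$ and $Z=(I+\kappa SB_0)^{-1}S$. Thus $Z-D_s^2G=\kappa Z(B-B_0)D_s^2G$ has rank at most $T$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}
Write $\xi=(s,\zeta,\eta,\xi_k)\in\R^{TL}\times\R^L\times\R^2\times\R$, and let $\rho:=|\zeta|$.

\medskip
\emph{Step 1: Definition of $g$ and $W$, and proof of \textup{(i)} and \textup{(ii)}.}
Define convex nondecreasing functions of $\rho\geq0$ by
$$
p_0:=\phi_\delta,\qquad p(\rho):=\frac{\phi_r(\rho-\delta+r)+\rho-\delta+r}2,\qquad q''=\frac{\delta(p_0+\delta)}{p_0^2},\quad q(0)=q'(0)=0.
$$
Thus $p=0$ for $\rho\leq\delta-2r$, and $p'=p_0'=1$ for $\rho\geq\delta$. Near $\zeta=0$, all three are smooth functions of $|\zeta|^2$. As functions of $\zeta$ on $\{|\zeta|\leq R_*\}$, they have derivatives up to order three bounded by $K$. Let $P:=p+\nu q$ and $P_0:=p_0+\nu q$.

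Next define the $T$-periodic functions
\begin{gather*}
\theta:=-\delta\dot\beta,\qquad\bar m(\tau):=\delta^3\int_0^\infty e^{-\delta t}\dot\beta(\tau-t)^2\,dt,\qquad m:=\bar m-\delta^3+\delta^2\theta\beta,\\
\gamma(\tau):=\frac{\delta^7T}{2\pi}\Bigl(\cos\frac{2\pi\tau}T,\ \sin\frac{2\pi\tau}T\Bigr).
\end{gather*}
By Lemma \ref{lem:game}(c),
\begin{equation}\label{eq:m}
|\theta|+|\dot\theta|\leq C\delta,\qquad c\delta^2\leq\bar m\leq C\delta^2,\qquad\dot{\bar m}+\delta\bar m=-\delta^2\theta\dot\beta.
\end{equation}
Set
$$
\kappa:=1+\theta P(\rho)\in[1/2,2]\quad\text{and}\quad
g:=G(s,\kappa,\tau)+mP(\rho)+\delta^3P_0(\rho)+\gamma\cdot\eta.
$$
By \eqref{eq:G}, we have $Dg=(V,N\zeta/\rho,\gamma,0)$, where
$$
N=N(\rho,\mu):=\mu P'(\rho)+\delta^3P_0'(\rho)\quad\text{and}\quad\mu:=m-\theta\Psi(V).
$$
Since $\mu=\bar m+O(\delta^3)$, \eqref{eq:m} gives $0\leq\mu\leq1$. Hence $N\geq0$, and $N$ is nondecreasing in $\rho$ for fixed $\mu$. Define
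$$
W:=\diag\bigl(Z,(N/\rho)I_L,0\bigr).
$$
Apart from the block $D_s^2G-Z$, the matrix $D^2g-W$ has the form $v\otimes\zeta+\zeta\otimes v$ for some $v\in\R^k$. So (i) follows from Lemma \ref{lem:HJ}. By \eqref{eq:phi}, $N/\rho\geq\delta^3/R_*$. Also, $[\gamma]\geq(2/\pi)\delta^7[\tau]$. This proves (ii).

\medskip
\emph{Step 2: Decomposition of $f$.}
For a function $v$ of $\rho$, let $\cD v:=v-(\rho-\delta)v'$, so that $(\cD v)'=(\delta-\rho)v''$. By \eqref{eq:G},
\begin{align*}
g-\xi\cdot Dg&=\Phi-y\cdot V-\Psi(V)-\delta N+\mu\,\cD P+\delta^3\cD P_0,\\
g_\tau&=\Phi_\tau+\bigl(\dot m-\dot\theta\Psi(V)\bigr)P+\dot\gamma\cdot\eta.
\end{align*}
Let $\sigma:=\dot m-\dot\theta\Psi(V)+\delta(\mu+\delta^3)$. The differential equation in \eqref{eq:m} gives
\begin{equation}\label{eq:sigma}
\sigma=(\dot\theta+\delta\theta)\bigl(\delta^2\beta-\Psi(V)\bigr).
\end{equation}
Using \eqref{eq:leak}, we obtain $f=\nu^{-1}f_0+f_1+f_2+f_3+f_4+\nu f_5$, where
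\begin{align*}
f_0&:=\frac1L\sum_{j,i}(-1)^ja_j\hat\phi_r(t_{ji})-\Psi(V)-\delta N+\mu\,\cD p+\delta^3\cD p_0,\\
f_1&:=-\frac1L\sum_{j,i}\frac{(-1)^j}{2Ta_j}\phi_r(t_{ji})-\dot\gamma\cdot\eta,\qquad f_2:=-\sigma p,\qquad f_3:=\frac{\delta^3}L\tr Z,\\
f_4&:=\mu\bigl(\cD q+\delta p+\delta^3p'/\rho\bigr)+\delta^3\bigl(\cD q+\delta p+\delta^3p_0'/\rho\bigr),\\
f_5&:=-\frac1L\sum_{j,i}(-1)^j\dot\ell_j\psi(t_{ji})-\bigl(\dot m-\dot\theta\Psi(V)\bigr)q+\delta^3(\mu+\delta^3)q'/\rho.
\end{align*}

Fix $X$ and $\tilde X$, and put $\mathsf w:=\delta^3L^{-1}\norm{W(X)}_1$. By (i) and (ii), $c\delta^6\leq\mathsf w\leq K$. From the formulas for $Dg$, $\mu$, $\kappa$, and $y=s-\kappa D\Psi(V)$, we have
\begin{equation}\label{eq:increments}
\begin{gathered}
[V]+[N]\leq2[Dg],\qquad[\tau]+[\mu]\leq C\delta^{-7}[Dg],\\
[\kappa]\leq C\delta[\xi]+K[Dg],\qquad[y]\leq C[\xi]+K[Dg].
\end{gathered}
\end{equation}
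Since $|\partial_\tau D_y\Phi|\leq C\sqrt T$, the Cauchy--Schwarz inequality also gives
\begin{equation}\label{eq:slopes}
\frac1L\sum_{j,i}\bigl|\varphi_j'(t_{ji},\tau)-\varphi_j'(\tilde t_{ji},\tau)\bigr|\leq\sqrt T\bigl([V]+C\sqrt T[\tau]\bigr)\leq CT\delta^{-7}[Dg].
\end{equation}

\medskip
\emph{Step 3: We prove $[f_0]\leq C\delta[Dg]$.}
By \eqref{eq:phi} and \eqref{eq:leak}, $a_j|\hat\phi_r'|\leq r\varphi_j''$. The $\tau$-derivative of the sum in $f_0$ is bounded by $CrT$. So by \eqref{eq:slopes}, the increment of this sum is at most $CrT\delta^{-7}[Dg]\leq C\delta[Dg]$. The increments of $\Psi(V)$ and $\delta N$ are at most $C\delta[Dg]$ by \eqref{eq:V-bound} and \eqref{eq:increments}.

It remains to treat $Q(\rho,\mu):=\mu\,\cD p+\delta^3\cD p_0$. We have
$$
0\leq Q_\rho\leq(\delta-\rho)_+N_\rho\quad\text{and}\quad0\leq Q_\mu=\cD p\leq r.
$$
By symmetry, we may assume $\rho\leq\tilde\rho$. Then
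\begin{align*}
[Q]&\leq r[\mu]+(\delta-\rho)_+\bigl(N(\tilde\rho,\tilde\mu)-N(\rho,\tilde\mu)\bigr)\\
&\leq r[\mu]+\delta[N]+(\delta-\rho)_+P'(\rho)[\mu].
\end{align*}
Since $p'$ vanishes on $[0,\delta-2r]$, we have $(\delta-\rho)_+P'(\rho)\leq2r+K\nu\leq3r$. Hence $[Q]\leq C\delta[Dg]$ by \eqref{eq:increments}.

\medskip
\emph{Step 4: The remaining terms.}
Let $\mathcal E$ denote any quantity bounded by
$$
K\nu^{1/4}\bigl([\xi]+\nu^{-1}[Dg]\bigr).
$$
This includes $K[Dg]$. By \eqref{eq:hierarchy}, $\mathcal E\leq\delta(\mathsf w[\xi]+\nu^{-1}[Dg])$. It therefore suffices to bound each of $[f_1],\dots,[f_4]$ and $\nu[f_5]$ by $C\delta\mathsf w[\xi]+\mathcal E$.

The gradient of $f_1$ in $(y,\eta)$ has norm at most $T^{-1/2}+\delta^7\leq2\delta^7$, and $|\partial_\tau f_1|\leq K$. By \eqref{eq:increments},
$$
[f_1]\leq C\delta^7[\xi]+\mathcal E\leq C\delta\mathsf w[\xi]+\mathcal E.
$$

For $f_2$, let $e_{ji}:=1-|\phi_r'(t_{ji})|\in[0,1]$. By \eqref{eq:phi} and \eqref{eq:leak}, $\varphi_j''\geq e_{ji}/r\geq e_{ji}/\delta^2$. Then \eqref{eq:Z} gives $|Z_{ji}|\geq e_{ji}/(9\delta^2)$. Hence, for every $j$,
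$$
\bigl|b_j-|V_j|^2\bigr|\leq\frac CL\sum_ie_{ji}+K\nu\leq\frac{C\delta^2}L\norm Z_1+K\nu.
$$
Since $|\delta^2\beta-\Psi(V)|\leq2\delta^2\max_j|b_j-|V_j|^2|$, \eqref{eq:sigma} yields $|\sigma(X)|\leq C\delta^2\mathsf w$. Moreover, $\sigma$ is a $K$-Lipschitz function of $(V,\tau)$, and $|p'|\leq1$. Thus $[f_2]\leq C\delta^2\mathsf w[\xi]+\mathcal E$.

For $f_3$, we change the three arguments $\kappa$, $\partial_j\Psi_0$, and $\varphi_j''$ in \eqref{eq:Z} one at a time, starting from $X$. The first change alters $Z_{ji}$ by at most $2[\kappa]\,|Z_{ji}(X)|$, the second by at most $K[V]$, and the third by at most $[\varphi_j''(t_{ji},\tau)]$. The function $\phi_r'''$ is $K$-Lipschitz and vanishes for $|t|\geq r$. So \eqref{eq:edge} gives
$$
|\varphi_j'''|\leq K\nu^{1/4}(1+\nu^{-1}\varphi_j'').
$$
We integrate this from $t_{ji}$ to $\tilde t_{ji}$ at fixed $\tau$, and then change $\tau$. Using \eqref{eq:slopes} and $L^{-1}\sum_{j,i}[t_{ji}]\leq\sqrt T[y]$, we get $L^{-1}\sum_{j,i}[\varphi_j''(t_{ji},\tau)]\leq\mathcal E$. Therefore
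$$
[f_3]\leq2[\kappa]\mathsf w+\mathcal E\leq C\delta\mathsf w[\xi]+\mathcal E.
$$

Regard $f_4$ as a function of $(\rho,\mu)$. For $\rho\geq\delta$, we have $(\cD q)'=-\delta+\delta^3/\rho^2$, and so $\partial_\rho f_4=0$. Since $\partial_\rho f_4$ is $K$-Lipschitz and $N_\rho\geq\delta^3p_0''$, \eqref{eq:edge} gives
$$
|\partial_\rho f_4|\leq K(\delta-\rho)_+\leq K\nu^{1/4}(1+\nu^{-1}N_\rho).
$$
We integrate in $\rho$ at fixed $\mu$, and use $|\partial_\mu f_4|+|N_\mu|\leq K$ and \eqref{eq:increments}. This gives $[f_4]\leq\mathcal E$.

Finally, $f_5$ is $K$-Lipschitz in $(y,\rho,\tau)$, so $\nu[f_5]\leq\mathcal E$. Together with Step 3, these estimates prove (iii). \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:unbounded}}\label{sec:main}

We need a smooth extension lemma of the type used in \cite{NV07} and \cite[Proposition~2.1]{Kim}, with control of the ellipticity constants.

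\begin{lemma}\label{lem:extension}
Let $0<\varepsilon<1/3$, and let $\cK\subset\Sym(n)$ be a finite disjoint union of compact smooth submanifolds without boundary. Suppose that $|\tr(M-\tilde M)|\leq\varepsilon\norm{M-\tilde M}_1$ for all $M,\tilde M\in\cK$. Then some $F\in C^\infty(\Sym(n))$ vanishes on $\cK$ and satisfies \eqref{eq:ellipticity} with $\lambda=1-3\varepsilon$ and $\Lambda=1+3\varepsilon$.
\end{lemma}

\begin{proof}
All norms and Lipschitz constants below refer to $\norm\cdot_1$. On each tangent space of $\cK$, the trace has norm at most $\varepsilon$. By the Hahn--Banach theorem and a partition of unity, there are linear functionals $l_N$ on $\Sym(n)$, depending smoothly on $N\in\cK$, that have norm at most $3\varepsilon/2$ and agree with the trace on $T_N\cK$. Let $\pi$ be the Euclidean nearest point projection onto $\cK$. Near $\cK$, set
$$
\Theta_1(M):=\tr\pi(M)+l_{\pi(M)}\bigl(M-\pi(M)\bigr).
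$$
Then $\Theta_1=\tr$ on $\cK$, and $D\Theta_1(N)=l_N$ for $N\in\cK$. On a sufficiently small neighborhood $U$ of $\cK$, the function $\Theta_1$ is $2\varepsilon$-Lipschitz. This follows from the mean value theorem for nearby pairs of points, and from the hypothesis and continuity for the other pairs.

Extend $\Theta_1|_U$ to a $2\varepsilon$-Lipschitz function $\Theta_2$ on $\Sym(n)$. Let $\chi\in C_c^\infty(U;[0,1])$ equal $1$ near $\cK$, and let $\Theta_3$ be a mollification of $\Theta_2$. If the mollification scale is small, then $\Theta:=\chi\Theta_2+(1-\chi)\Theta_3$ is smooth and $3\varepsilon$-Lipschitz. Since $\norm N_1=\tr N$ for $N\geq0$, the operator $F:=\tr-\Theta$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:unbounded}]
Let $n$ be large, and take $\delta:=n^{-1/C_0}$. Let $A_i$, $g$, and $W$ be given by Lemma \ref{lem:involutions} and Proposition \ref{prop:profile}. For $x\neq0$, put
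$$
\omega:=x/|x|,\qquad\xi_i:=\ip{A_i\omega}{\omega},\qquad\tau:=-\nu\log|x|^2.
$$
With a constant $R\geq1$ to be chosen in Step 2, define
$$
u(x):=|x|^2g(\xi,\tau)+\tfrac R2\ip{A_kx}{x}.
$$
Both $u/|x|^2$ and $H:=D^2u$ are functions of $z=(\pm\omega,\tau)$ in the compact analytic manifold $\cM:=\mathbb{RP}^{n-1}\times\R/T\Z$. We give $\cM$ the distance $d(z,\tilde z):=d(\omega,\tilde\omega)+[\tau]$. By \eqref{eq:haagerup}, $[\xi]\leq Cd(\omega,\tilde\omega)$.

\medskip
\emph{Step 1. For all $z,\tilde z\in\cM$, the matrix $M:=H(z)-H(\tilde z)$ satisfies}
\begin{equation}\label{eq:pair}
|\tr M|\leq C\delta\norm M_1\quad\text{and}\quad d(z,\tilde z)\leq C\norm M_1.
\end{equation}

Regard $u$ as a function of the quadratic forms $\ip{A_ix}{x}$, $0\leq i\leq k$. The chain rule gives $H=A_h+E_\omega YE_\omega^T$, where
\begin{gather*}
h=\bigl(2(g-\xi\cdot Dg-\nu g_\tau),\ 2Dg+Re_k\bigr),\\
Y=4\begin{pmatrix}
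\xi^TD^2g\,\xi+2\nu\xi\cdot Dg_\tau-\nu g_\tau+\nu^2g_{\tau\tau}&-(D^2g\,\xi+\nu Dg_\tau)^T\\
-(D^2g\,\xi+\nu Dg_\tau)&D^2g
\end{pmatrix}.
\end{gather*}
By Proposition \ref{prop:profile}(i), $Y=4\diag(0,W)+Y_1$, where $Y_1$ has rank at most $T+4$. In the operator norm, $Y_1$ is bounded by $K$ and is $K\sqrt L$-Lipschitz in $(\xi,\tau)$. Since $\norm W_1\geq c\delta^3L$, we have
$$
\norm Y_1-C\norm Y\geq4\norm W_1-K\geq\norm W_1\geq1.
$$
Lemma \ref{lem:reading} now gives
\begin{equation}\label{eq:lower}
n[Dg]+\norm{W(X)}_1\,d(\omega,\tilde\omega)\leq C\norm M_1,
\end{equation}
where $X=(\xi,\tau)$ corresponds to $z$. With Proposition \ref{prop:profile}(ii), this proves the second inequality in \eqref{eq:pair}.

Because $A_i^2=I$, the diagonal entries of $E_\omega^TE_\omega$ equal $1$. Since $W$ is diagonal and $2n\nu\delta^3/L=4$, we obtain
$$
\tr H=2n\nu f+e,\quad\text{where}\quad e:=\sum_{i=1}^kh_i\tr A_i+\tr(E_\omega Y_1E_\omega^T).
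$$
Proposition \ref{prop:profile}(iii) and \eqref{eq:lower} give $2n\nu[f]\leq C\delta\norm M_1$. By the bounds on $Y_1$, including the bound on its rank,
$$
|e(z)-e(\tilde z)|\leq2\sqrt k\,[Dg]+K\sqrt L\,d(z,\tilde z)\leq\delta\bigl(n[Dg]+\norm{W(X)}_1\,d(\omega,\tilde\omega)\bigr).
$$
The last inequality uses Proposition \ref{prop:profile}(ii) and \eqref{eq:hierarchy}. Applying \eqref{eq:lower} once more completes Step 1.

\medskip
\emph{Step 2. For a suitable $R\leq K$, all $z,\tilde z\in\cM$, and all $t\in[0,1]$, the matrix $M:=H(z)-tH(\tilde z)$ satisfies}
\begin{equation}\label{eq:cone}
|\tr M|\leq C\delta\norm M_1\quad\text{and}\quad(1-t)+d(z,\tilde z)\leq C\norm M_1.
\end{equation}

The matrix $H-RA_k$ does not depend on $R$ and has trace norm at most $Kn$. Choose $R\leq K$ so that this norm is at most $\delta nR$. Then $\norm H_1\leq2nR$ and $|\tr H|\leq2\delta nR$. Since $g$ is independent of $\xi_k$, we have $h_k=R$. So Lemma \ref{lem:reading} gives $nR(1-t)\leq C\norm M_1$. Consequently,
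$$
(1-t)\norm{H(\tilde z)}_1\leq C\norm M_1\quad\text{and}\quad(1-t)|\tr H(\tilde z)|\leq C\delta\norm M_1.
$$
Now \eqref{eq:cone} follows by applying \eqref{eq:pair} to $H(z)-H(\tilde z)=M-(1-t)H(\tilde z)$.

\medskip
\emph{Step 3: Perturbation.}
Suppose we add to $H$ a map $\cM\to\Sym(n)$ whose supremum and Lipschitz constant, in the trace norm, are at most $c\delta$. Then $M$ changes by at most
$$
c\delta\bigl((1-t)+d(z,\tilde z)\bigr)\leq\delta\norm M_1,
$$
provided $c$ is small. Hence \eqref{eq:cone} persists with a larger absolute constant.

Choose a real analytic function $v$ on $\cM$ that is very close to $u/|x|^2$ in $C^3(\cM)$, and define
$$
w(x):=|x|^2v(z),\qquad w(0):=0.
$$
The map $H_\alpha:=|x|^\alpha D^2(|x|^{-\alpha}w)$ is well defined on $\cM$, and
$$
H_\alpha-H_0=-\alpha\,\frac{Dw\otimes x+x\otimes Dw+wI}{|x|^2}+\alpha(\alpha+2)\,\frac{w\,x\otimes x}{|x|^4}.
$$
For $0\leq\alpha\leq1$, the supremum and the Lipschitz constant of this difference on $\cM$ are at most $\alpha n^C$. Thus, after enlarging $C$, the estimates \eqref{eq:cone} hold for $H_\alpha$ whenever $0\leq\alpha\leq n^{-C}$. Write the constant $C\delta$ in the first of these estimates as $\varepsilon$.

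\medskip
\emph{Step 4: The operators.}
By \eqref{eq:cone} with $t=1$ and with $t=0$, the map $H_0$ is a smooth embedding of $\cM$ that omits $0$, and Lemma \ref{lem:extension} applies to $\cK:=H_0(\cM)\cup\{0\}$. We obtain a smooth $F$ with $F(0)=0$ and $F(D^2w)=0$ in $\R^n\setminus\{0\}$.

For $0<\alpha\leq n^{-C}$, let $\mathcal C:=\{tH_\alpha(z):t\geq0,\ z\in\cM\}$. By \eqref{eq:cone} and scaling, $|\tr(N-\tilde N)|\leq\varepsilon\norm{N-\tilde N}_1$ for all $N,\tilde N\in\mathcal C$. Hence
$$
F_\alpha(M):=\inf_{N\in\mathcal C}\bigl\{\tr(M-N)+\varepsilon\norm{M-N}_1\bigr\}
$$
vanishes on $\mathcal C$. It is finite, is positively homogeneous of degree one, and satisfies \eqref{eq:ellipticity} with constants $1-\varepsilon$ and $1+\varepsilon$. Since $D^2w_\alpha\in\mathcal C$, we have $F_\alpha(D^2w_\alpha)=0$ in $\R^n\setminus\{0\}$.

We multiply each operator by a constant so that $\lambda=1$. For large $n$, both then satisfy \eqref{eq:ellipticity} with $\Lambda=1+n^{-c}$, where $c:=1/(2C_0)$.

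\medskip
\emph{Step 5: Behavior at the origin.}
Write $w_0:=w$ and $F_0:=F$. For $0\leq\alpha\leq n^{-C}$, the function $w_\alpha$ belongs to $C^1(\R^n)$, with $w_\alpha(0)=0$ and $Dw_\alpha(0)=0$. Let $\varphi\in C^2$ touch $w_\alpha$ from below at $0$. For $t>0$, minimize $w_\alpha-\varphi+|x|^4-tx_1$ over a fixed small closed ball centered at $0$. The minimizers tend to $0$ as $t\downarrow0$. They are nonzero, because the gradient at $0$ is $-te_1$. At these points, ellipticity gives $F_\alpha(D^2(\varphi-|x|^4))\leq0$. Letting $t\downarrow0$, we get $F_\alpha(D^2\varphi(0))\leq0$. Test functions from above are handled in the same way, so $w_\alpha$ is a viscosity solution in $\R^n$.

By construction, $w$ is real analytic away from $0$, and $w(\varrho x)=\varrho^2w(x)$ with $\varrho:=e^{T/(2\nu)}$. Its Hessian is bounded, so $w\in C^{1,1}(\R^n)$. If $w$ had a second order Taylor expansion at $0$, then the identity $w(x)=\varrho^{2j}w(\varrho^{-j}x)$ would force $w$ to be a quadratic form. This is impossible, since $H_0$ is injective on $\cM$. Finally, $w_\alpha\not\equiv0$ and $w_\alpha(\varrho^{-j}x)=\varrho^{-j(2-\alpha)}w_\alpha(x)$. Hence $w_\alpha\notin C^{1,\beta}(B_1)$ for $\beta>1-\alpha$.
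\end{proof}

\section{Proofs of Corollary \ref{cor:threshold} and Remark \ref{rem:cubic}}\label{sec:rest}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Part (i) combines Theorems \ref{thm:cordes} and \ref{thm:main}. For (ii), let $n_0:=\lceil\varepsilon^{-C_1}\rceil$. Here the absolute constant $C_1$ is so large that Theorem \ref{thm:unbounded} applies in dimension $n_0$ and $n_0^{-c}\leq\varepsilon$. Take the largest $\alpha$ allowed in that theorem. Then $\alpha>\varepsilon^C$ for a suitable $C$. For $n\geq n_0$, write points of $\R^n$ as $(x,y)\in\R^{n_0}\times\R^{n-n_0}$. The function $(x,y)\mapsto w_\alpha(x)$ is a viscosity solution of
$$
F_\alpha(D_x^2u)+\Delta_yu=0,
$$
as one sees by restricting test functions to the two factors. This equation has ellipticity constants $1$ and $1+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Remark \ref{rem:cubic}]
Normalize $P$ so that its maximum on the unit sphere is $P(e)=1$. Let $v\perp e$ be a unit vector, and let $\mu:=v^TD^2P(e)v$. The even part of $t\mapsto P(e\cos t+v\sin t)$ is
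$$
\cos^3t+\tfrac\mu2\cos t\sin^2t,
$$
and it takes values in $[-1,1]$. Letting $t\to0$ gives $\mu\leq3$, and taking $t=\pi/3$ gives $\mu\geq-6$.

The Hessian $H$ of $P/|x|$ at $e$ has the eigenvector $e$ with eigenvalue $2$, and its quadratic form equals $\mu-1$ at $v$. So all its eigenvalues lie in $[-7,2]$. Since $P$ is harmonic, $\tr H=-(n+3)$. Let $H_\pm$ be the positive and negative parts of $H$. From $t_+\leq\frac29(t+7)$ on $[-7,2]$, we get $\tr H_+\leq4n/3$. Therefore
$$
\tr H_-=\tr H_++n+3\geq\tfrac74\tr H_+.
$$
The Hessian at $-e$ is $-H$, so $F(H)=F(-H)=0$. By \eqref{eq:ellipticity}, $\lambda\tr H_-\leq\Lambda\tr H_+$. Since $\tr H_+>0$, we conclude that $\Lambda/\lambda\geq7/4$.
\end{proof}

\end{document}
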